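\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\def\Z{{\bf Z}}
\def\F{{\bf F}}
\def\GG{\mathcal{G}}
\def\OO{\mathcal{O}}
\def\Ga{\Gamma}
\def\la{\lambda}
\def\Tr{{\rm Tr}}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{lemc}{Lemma C}

\title{Expansion in $SL_d(\Z/q\Z)$, generators arbitrary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be any symmetric generating set of $SL_d(\Z/q\Z)$, with $q$
arbitrary. We show that the spectral gap of the Cayley graph is
controlled by the gaps of the quotients $PSL_d(\F_p)$, $p|q$, up to
a factor $O_d(L(q))$. Here $L(q)$ is at most the number of prime
factors of $q$ counted with multiplicity. This reduces the uniform
expansion problem for $SL_d(\Z/q\Z)$ to prime moduli up to that
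factor, but does not solve it.
\end{abstract}

\section{Introduction}

For a finite graph $\GG$, let $c(\GG)$ be the least value of
$|\partial X|/|X|$, where $X$ is a nonempty set containing at most
half of the vertices and $\partial X$ is the set of edges leaving it.
Let $\la(\GG)$ be the second smallest eigenvalue of the Laplacian,
which we do not normalize by the degree. It is standard that
$c(\GG)\ge\la(\GG)/2$. We write $\GG(G,S)$ for the Cayley graph of a
group $G$ with respect to a symmetric set $S$. We use the same
notation for quotients of $G$, keeping the multiple edges that arise.

Bourgain and Varj\'u \cite{BV} proved that a fixed finite set
generating a Zariski-dense subgroup of $SL_d(\Z)$ gives expanders
modulo all integers $q$. They left open whether $SL_d(\Z/q\Z)$ is an
expander uniformly in its generating set, a question of the kind
raised by Lubotzky and Weiss \cite{LW}. Their proof uses the fact that
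short words in a fixed set of integer matrices have small entries.
Nothing similar is available when the generators vary with $q$.

The purpose of this paper is to bound, for arbitrary generators, how
much expansion can be lost in passing from primes to a general
modulus. If $q=\prod p^{m_p}$, put
\[
\Omega(q)=\sum_{p|q}m_p,\qquad
L(q)=\max_{p|q}\;\frac1{\log p}\sum_{p'|q,\;p'\le p}m_{p'}\log p'.
\]
Then $1\le L(q)\le\Omega(q)\le\log_2q$, and $L(r)\le L(q)$ if $r|q$.

\begin{thm}
\label{th_main}
For each $d\ge2$ there is $c_d>0$ with the following property. Let
$q\ge2$, let $S$ be a symmetric generating set of $SL_d(\Z/q\Z)$, and
let $\la_p=\la(\GG(PSL_d(\F_p),S))$ for primes $p|q$. Then
\[
\la(\GG(SL_d(\Z/q\Z),S))\ge\frac{c_d}{L(q)}\,\min\{1,\min_{p|q}\la_p\}.
\]
\end{thm}

The size of $S$ is not restricted. The left side is at most
$\min\la_p$, so for moduli with bounded $L(q)$ the uniform expansion
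problem is equivalent to its prime case. Such moduli can have
arbitrarily many prime factors: if $q$ is square-free and each of its
primes exceeds the square of the previous one, then $L(q)\le2$.

We stress that the theorem falls short of settling the problem. The
function $L(q)$ is unbounded, and we prove nothing new modulo primes.
There the following is known, by \cite[Theorem 1.1]{BB} and by
\cite{BGT}, \cite{PS} respectively. The case $d=2$ of these results
goes back to Breuillard and Gamburd \cite{BrG} and to Helfgott
\cite{Hel}.

\begin{thma}[Becker, Breuillard]
For every $d$ and $0<\delta<1$ there are $\varepsilon>0$ and a set
$\mathcal P$ of primes, with at most $X^\delta$ members up to any $X$,
such that the following holds for $p\notin\mathcal P$. If $A$
generates $PSL_d(\F_p)$ and contains $1$, then
$|A.B|\ge(1+\varepsilon)|B|$ for all sets $B$ containing at most half
of the group.
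\end{thma}

\begin{thmb}[Breuillard, Green, Tao; Pyber, Szab\'o]
Every connected Cayley graph of $PSL_d(\F_p)$ has diameter
$O_d((\log p)^{a})$, where $a$ depends only on $d$.
\end{thmb}

\begin{cor}
\label{cr_main}
Let $\GG$ be any connected Cayley graph of $SL_d(\Z/q\Z)$, and let $P$
be the largest prime factor of $q$.
\begin{enumerate}
\item[(i)] We have $c(\GG)\gg_d L(q)^{-1}(\log P)^{-2a}$.
\item[(ii)] If no prime in $\mathcal P$ divides $q$, then
$c(\GG)\gg_{d,\delta}L(q)^{-1}$.
\end{enumerate}
\end{cor}

For general $q$, the closest earlier result that we know is the bound
$c(\log q)^{-A}$ for the spectral gap, due to Varj\'u
\cite[Corollary 4]{Va2}. For powers of a fixed prime, a bound of this
shape also follows from the diameter estimate of Dinai \cite{Din}.
Part (i) gives $(\log q)^{-1-o(1)}$ whenever $\log P=(\log q)^{o(1)}$,
which covers powers of a fixed prime, primorials and factorials.
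Products of boundedly many simple groups appear in
\cite[Section 8]{BGGT}. Salehi Golsefidy and Srinivas \cite{SS1},
\cite{SS2} studied the passage of a spectral gap to direct products
and to group extensions.

The same method applies to direct powers of any quasirandom group.

\begin{thm}
\label{th_power}
Let $H$ be a finite group whose nontrivial irreducible representations
have dimension at least $D\ge2$. Let $\mu$ be a probability measure on
$H^m$, $m\ge2$, whose projection to every pair of coordinates is
uniform. Then $\|\rho(\mu)\|\le D^{-c/m}$ for every nontrivial
irreducible representation $\rho$ of $H^m$, where $c>0$ is absolute.
\end{thm}

Consequently, the convolution of $O(m^2\log|H|/\log D)$ copies of
$\mu$ is within $|H|^{-2m}$ of the uniform measure at every point. For
$H=SL_2(\F_p)$ with $p\ge5$, this is $O(m^2)$ copies. Gowers and Viola
\cite{GV} needed exponentially many. Derksen, Lee and Viola \cite{DLV}
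reduced the number to $m^{O(1)}$, starting from measures that are
uniform on triples of coordinates.

\section{Notation and outline of the proof}

Implied constants depend only on $d$ unless we say otherwise. We write
$A.B$ for a product set, $\prod_kA$ for the $k$-fold product set, and
$\mu^{(k)}$ for the $k$-fold convolution. Put $G_r=SL_d(\Z/r\Z)$ and
$H_p=PSL_d(\F_p)$. For $s|r$, let $\Ga_s$ be the kernel of the
reduction $G_r\to G_s$. The modulus $r$ will be clear from the
context.

Representations are complex and unitary. The \emph{level} of an
irreducible representation $\rho$ of $G_q$ is the least $r|q$ such
that $\rho$ factors through $G_r$. Then $\rho=\bigotimes_{p|r}\rho_p$,
where $\rho_p$ is irreducible and its level is the exact power of $p$
in $r$.

Given a symmetric subset $S$ of a finite group $G$, let $\la(\rho)$ be
the least eigenvalue of $\sum_{g\in S}(1-\rho(g))$. For a quotient $H$
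of $G$, let $\la(H)$ be the minimum of $\la(\rho)$ over the nontrivial
irreducible representations of $H$. Thus $\la(H)=\la(\GG(H,S))$.
Finally, if $N$ is normal in $G$ and $\rho$ is irreducible, put
\[
\theta(\rho,N)=\frac{\dim{\rm span}\,\rho(N)}{\dim\rho},
\]
where the linear span is taken in the space of operators.

The main tool is the following inequality, valid in any finite group.

\begin{prp}
\label{pr_key}
Let $N$ be a normal subgroup of a finite group $G$, and let $\rho$ be
an irreducible representation with $\theta=\theta(\rho,N)<1$.
\begin{enumerate}
\item[(a)] For any symmetric $S\subset G$, we have
$\la(\rho)\ge\frac12(1-\theta)\la(G/N)$.
\item[(b)] Let $\mu$ be a probability measure on $G$ whose norm in
every nontrivial irreducible representation of $G/N$ is at most
$\beta\le1$. Then $\|\rho(\mu)\|^2\le\beta+(1-\beta)\theta$.
\end{enumerate}
\end{prp}

To prove it, we average the projection onto an almost invariant vector
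over $N$ and take the operator square root. The matrix inequality that
we need is familiar in quantum information, and belongs to the circle
of ideas in \cite{PSt}, \cite{Uhl} and \cite{AY}. Quadratic
expressions in an eigenfunction were used to pass to a quotient by
Lindenstrauss and Varj\'u \cite{LV}, and an induction over normal
subgroups is the basis of \cite{Va2}.

If two normal subgroups commute, one of them has $\theta\le1$. This
will let us remove about half of the prime factors of the level while
losing a factor $2+o(1)$ in the gap. The precise constant $2$ is what
makes the total loss linear.

In the next three statements, $q$ and $S$ are as in Theorem
\ref{th_main}, and all moduli divide $q$.

\begin{prp}
\label{pr_cut}
There is $r_0=r_0(d)$ such that the following holds. If $\rho$ has
level $r\ge r_0$, then $r$ has a divisor $s>1$ with
$\la(\rho)\ge\la(G_s)/4$, all of whose prime factors are at least
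$r^{1/(4d^2L(r))}$.
\end{prp}

\begin{prp}
\label{pr_many}
Let $a_k$ be the minimum of $\la(G_r)$ over $r>1$ with
$\Omega(r)\le k$. Then $a_k\gg a_{1600}/k$ for all $k\ge1$.
\end{prp}

\begin{prp}
\label{pr_few}
Let $0<\kappa\le1$, and suppose that every prime factor of $r$ is at
least $r^\kappa$. If $r$ is large enough in terms of $d$ and $\kappa$,
then $\la(G_r)\gg_{d,\kappa}\min_{p|r}\la_p$.
\end{prp}

\begin{proof}[Proof of Theorem \ref{th_main}]
Write $\la_*=\min\{1,\min_{p|q}\la_p\}$. If $r$ is bounded in terms of
$d$, then $\la(G_r)\gg1$, because $\GG(G_r,S)$ is connected and has
boundedly many vertices.

We first show that $a_{1600}\gg\la_*$. Let $\rho$ have level
$r\ge r_0$ with $\Omega(r)\le1600$, and take $s$ from Proposition
\ref{pr_cut}. All prime factors of $s$ are at least $s^\kappa$, where
$\kappa=1/(6400d^2)$. Either $s$ is bounded or Proposition
\ref{pr_few} applies. In both cases $\la(\rho)\gg\la_*$.

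Now let $\rho$ have any level $r\ge r_0$, and again take $s$ from
Proposition \ref{pr_cut}. The lower bound on its prime factors gives
$\Omega(s)\le4d^2L(q)$. By Proposition \ref{pr_many}, we have
$\la(\rho)\ge\la(G_s)/4\gg\la_*/L(q)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr_main}]
Let $v$ be a unit vector in a nontrivial irreducible representation of
$H_p$. The mean of $\|gv-v\|^2$ over the group is $2$. If the Cayley
graph has diameter $D$, some $g\in S$ therefore satisfies
$\|gv-v\|^2\ge2/D^2$. Hence $\la_p\ge D^{-2}$, and Theorem B gives (i).

For $p\notin\mathcal P$, Theorem A says that the graph has vertex
expansion at least $\varepsilon$. Alon's inequality \cite{Alo} then
gives $\la_p\ge\varepsilon^2/(4+2\varepsilon^2)$, whatever the degree.
This gives (ii).
\end{proof}

\section{Passing to a quotient}

\begin{proof}[Proof of Proposition \ref{pr_key}]
Let $V$ be the space of $\rho$. We write $gv$ for $\rho(g)v$. The
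group acts unitarily by conjugation on ${\rm End}(V)$, equipped with
the Hilbert--Schmidt inner product. For a unit vector $v$, let $P_v$
be the orthogonal projection onto its span, and put
\[
\sigma_v=\frac1{|N|}\sum_{n\in N}P_{nv},\qquad X_v=\sigma_v^{1/2}.
\]
Then $\|X_v\|_2=1$, and $X_v$ is fixed by $N$. Since $N$ is normal, we
also have $gX_vg^{-1}=X_{gv}$.

We claim that for all unit vectors $u,v$,
\begin{equation}
\label{eq_aff}
|\langle v,u\rangle|^2\le\Tr(X_uX_v).
\end{equation}
Define $A_v:l^2(N)\to V$ by $A_v\delta_n=|N|^{-1/2}nv$. Then
$A_vA_v^*=\sigma_v$ and $\Tr(A_u^*A_v)=\langle v,u\rangle$. The polar
decomposition gives $A_v=X_vU_v$ with $\|U_v\|\le1$. H\"older's
inequality for Schatten norms now yields
\[
|\langle v,u\rangle|\le\|X_uX_v\|_1
\le\|X_u^{1/2}\|_4\,\|X_u^{1/2}X_v^{1/2}\|_2\,\|X_v^{1/2}\|_4
=\Tr(X_uX_v)^{1/2},
\]
as claimed.

By Schur's lemma, the operators fixed by $G$ are the scalars. Write
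$X_v$ as the sum of a scalar and an operator $Y_v$ of trace $0$. The
rank of $X_v$ is the dimension of the span of $Nv$, which is at most
$\theta\dim V$. The norm $b_v$ of the scalar part thus satisfies
\[
b_v^2=\frac{(\Tr X_v)^2}{\dim V}\le\frac{{\rm rank}\,X_v}{\dim V}
\le\theta.
\]
Moreover, $Y_v$ lies in a representation of $G/N$ without invariant
vectors, namely the operators of trace $0$ that are fixed by $N$.

For (a), let $v$ be an eigenvector for $\la(\rho)$. By (\ref{eq_aff}),
\[
1-\langle gX_vg^{-1},X_v\rangle\le1-|\langle gv,v\rangle|^2
\le2(1-{\rm Re}\langle gv,v\rangle).
\]
Sum this over $g\in S$. The right side becomes $2\la(\rho)$, and the
left side becomes at least $\la(G/N)\|Y_v\|_2^2\ge(1-\theta)\la(G/N)$.

For (b), let $u,v$ be unit vectors. Convexity and (\ref{eq_aff}) give
\[
|\langle\rho(\mu)v,u\rangle|^2
\le\sum_g\mu(g)\langle gX_vg^{-1},X_u\rangle
\le b_ub_v+\beta\|Y_u\|_2\|Y_v\|_2.
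\]
By Cauchy--Schwarz, $b_ub_v+\|Y_u\|_2\|Y_v\|_2\le1$. The last
expression is therefore at most $\beta+(1-\beta)\theta$.
\end{proof}

The remaining lemmas of this section provide subgroups with small
$\theta$. Note that $\theta$ is multiplicative in direct products:
\[
\theta(\rho_1\otimes\rho_2,N_1\times N_2)
=\theta(\rho_1,N_1)\,\theta(\rho_2,N_2).
\]

\begin{lem}
\label{lm_comm}
If $N$ and $N'$ are normal subgroups that commute elementwise, then
$\theta(\rho,N)\theta(\rho,N')\le1$. In particular, if $\rho$ is an
irreducible representation of $G_r$ and $r=r_1r_2$, then
$\theta(\rho,\Ga_{r_i})\le1$ for $i=1$ or $i=2$.
\end{lem}

\begin{proof}
By Clifford's theorem, the restriction of $\rho$ to $N$ has $k$
distinct constituents, of a common dimension $f$ and a common
multiplicity $e$. So $\dim\rho=kef$. The span of $\rho(N)$ has
dimension $kf^2$, and its commutant has dimension $ke^2$. The
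commutant contains $\rho(N')$, which proves the inequality.

Matrices $1+r_1X$ and $1+r_2Y$ commute modulo $r_1r_2$, whether or not
$r_1$ and $r_2$ are coprime. This gives the second statement.
\end{proof}

\begin{lem}
\label{lm_local}
Let $\rho$ have level $p^n$, $n\ge1$, and put $l=\lceil n/2\rceil$.
Then $\dim\rho\ge p^n/8$. If $n\ge2$ and $l\le m\le n$, then
$\theta(\rho,\Ga_{p^m})\le8p^{l-m}$.
\end{lem}

\begin{proof}
We work in $G_{p^n}$. Let $E_{ij}$ be the matrix units, and put
$z=1+p^{n-1}E_{12}$. The conjugates of $z$ generate $\Ga_{p^{n-1}}$.
For $n=1$ this holds because elementary matrices generate $G_p$. For
$n\ge2$ it holds because the conjugates of $E_{12}$ span the matrices
of trace $0$ over $\F_p$. Hence $\rho(z)\ne1$.

It follows that a faithful character of the cyclic group
$U=\{1+xE_{12}\}$ occurs in $\rho$. Conjugation by
$h_t={\rm diag}(t,t^{-1},1,\ldots,1)$ replaces $x$ by $t^2x$. Modulo a
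prime power, at least half of the residues are units and $1$ has at
most four square roots. So at least $p^n/8$ characters of $U$ occur.

Now let $n\ge2$ and $l\le m\le n$. The group $\Ga_{p^m}$ is abelian.
Let $\OO_m$ be the set of its characters that occur in $\rho$, so that
$\theta(\rho,\Ga_{p^m})=|\OO_m|/\dim\rho$. The set $\OO_l$ is a single
orbit under conjugation, so all fibres of the restriction map
$\OO_l\to\OO_m$ have the same size.

Choose $\xi\in\OO_l$ with $\xi(z)\ne1$. It is faithful on
$U\cap\Ga_{p^l}$, which is cyclic of order $p^{n-l}$. If $t$ is a unit
and $t\equiv1\bmod p^{n-m}$, then $h_t$ commutes with $\Ga_{p^m}$.
Thus the conjugates of $\xi$ by these $h_t$ lie in a single fibre.
Different values of $t^2$ modulo $p^{n-l}$ give different conjugates,
and there are at least $p^{m-l}/8$ such values. Therefore
$|\OO_m|\le8p^{l-m}|\OO_l|\le8p^{l-m}\dim\rho$.
\end{proof}

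\begin{proof}[Proof of Proposition \ref{pr_cut}]
By Lemma \ref{lm_local}, a representation of level $p^n\ge64$ has
dimension at least $p^{n/2}$. Multiplying over the primes gives
$\dim\rho\gg r^{1/2}$.

List the exact prime powers dividing $r$ in increasing order of the
primes. Let $r_1$ be the longest initial product, possibly empty, that
does not exceed $r^{1/(4d^2)}$. Put $s=r/r_1$. The subgroup $\Ga_s$ of
$G_r$ is isomorphic to $G_{r_1}$, so it has at most $r^{1/4}$
elements. Hence $\theta(\rho,\Ga_s)\ll r^{-1/4}$. This is at most
$1/2$ for large $r$, and Proposition \ref{pr_key} gives
$\la(\rho)\ge\la(G_s)/4$.

Let $p$ be the least prime factor of $s$. The part of $r$ made of
primes up to $p$ exceeds $r^{1/(4d^2)}$. By the definition of $L$, it
is at most $p^{L(r)}$. This is the required bound on $p$.
\end{proof}

\section{Moduli with many prime factors}

We begin by solving the recursion that will arise.

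\begin{lem}
\label{lm_rec}
Let $a_k$ be a non-increasing sequence of nonnegative numbers such
that
\begin{equation}
\label{eq_rec}
a_k\ge\min\Big\{a_{k-1},\;\frac12\Big(1-\frac{20}{\sqrt k}\Big)
a_{\lfloor k/2+2\sqrt k\rfloor}\Big\}
\qquad\text{for }k>1600.
\end{equation}
Then $a_k\ge e^{-200}a_{1600}/k$ for all $k\ge1$.
\end{lem}

\begin{proof}
The function $f(x)=x\exp(-200/\sqrt x)$ is increasing and at most $x$.
Let $k>1600$ and $k'=k/2+2\sqrt k$. Then $k'\le0.55k$, so
$1/\sqrt{k'}-1/\sqrt k\ge0.3/\sqrt k$. Hence
\[
\frac{f(k)}{f(k')}\ge\frac{2e^{60/\sqrt k}}{1+4/\sqrt k}
\ge2e^{56/\sqrt k}\ge\frac2{1-20/\sqrt k}.
\]
The bound $a_k\ge a_{1600}f(1)/f(k)$ is clear for $k\le1600$, and it
now follows for all $k$ by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr_many}]
It suffices to verify (\ref{eq_rec}). Let $\rho$ have level $r$ with
$\Omega(r)=k>1600$. We first find a prime $p$, with exact power $p^n$
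in $r$, and an integer $1\le m\le n$ such that
\begin{equation}
\label{eq_slack}
m\le n/2+\sqrt k
\qquad\text{and}\qquad
\theta(\rho_p,\Ga_{p^m})\le20/\sqrt k.
\end{equation}

Suppose that some prime has exponent $n\ge\sqrt k$ in $r$. Take this
prime and $m=\lceil n/2\rceil+\lfloor\sqrt k/2\rfloor$. Lemma
\ref{lm_local} gives
$\theta(\rho_p,\Ga_{p^m})\le16\cdot2^{-\sqrt k/2}\le20/\sqrt k$.

Otherwise all exponents are less than $\sqrt k$. Then $r$ has more
than $\sqrt k$ distinct prime factors, and the largest of them, $p$,
exceeds $\sqrt k$. Take $m=n$. The subgroup $\Ga_{p^m}$ is trivial, so
$\theta(\rho_p,\Ga_{p^m})=1/\dim\rho_p\le8/\sqrt k$. This proves
(\ref{eq_slack}).

Write $\rho=\rho_p\otimes\rho'$, and factor $r/p^n=r_1r_2$ with
$\Omega(r_i)\le(k-n+1)/2$ for $i=1,2$. By Lemma \ref{lm_comm}, we may
assume that $\theta(\rho',\Ga_{r_1})\le1$. Put $s=p^mr_1$. Then
\[
\Omega(s)\le k/2+2\sqrt k
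\qquad\text{and}\qquad
\theta(\rho,\Ga_s)\le20/\sqrt k.
\]
Proposition \ref{pr_key} gives
$\la(\rho)\ge\frac12(1-20/\sqrt k)\la(G_s)$, and (\ref{eq_rec})
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_power}]
Every irreducible representation of $H^m$ is a tensor product of $m$
factors. Call the number of nontrivial factors its weight. Let
$\beta_k$ be the largest value of $\|\rho(\mu)\|$ over weights
$1,\ldots,k$. Let $a_k$ be the largest number in $[0,1/2]$ with
$\beta_k\le D^{-a_k}$. By hypothesis $\beta_2=0$, so $a_1=a_2=1/2$.

Let $\rho$ have weight $k\ge3$, and let $1\le j\le k$. Set aside $j$
of the nontrivial factors, and divide the others into two groups of at
most $\lceil(k-j)/2\rceil$ factors. Keep the $j$ factors together with
the group of larger total dimension. Let $N$ be the subgroup of
elements that are trivial in all the coordinates kept. Then
$\theta(\rho,N)\le D^{-j}$, and $H^m/N$ has at most
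$k'=\lceil(k-j)/2\rceil+j$ coordinates.

Put $x=D^{-a_{k'}}$. We have $1-x\le\log(1/x)$ and
$D^{-j}/x\le2^{1/2-j}$. Part (b) of Proposition \ref{pr_key} gives
\[
\|\rho(\mu)\|^2\le x+(1-x)D^{-j}
\le x\exp\big((1-x)D^{-j}/x\big)\le x^{1-2^{1/2-j}}.
\]
Hence $a_k\ge\min\{a_{k-1},\frac12(1-2^{1/2-j})a_{k'}\}$.

With $j=1$ we have $k'<k$, so $a_k\ge a_{k-1}/7$. Thus $a_{1600}$ is
bounded below by an absolute constant. With $j=\lfloor\sqrt k\rfloor$
we obtain (\ref{eq_rec}), and Lemma \ref{lm_rec} completes the proof.
\end{proof}

\section{Moduli with few prime factors}

Here we can afford to lose any constant factor. We use the method of
Sarnak and Xue \cite{SX} and of Bourgain and Gamburd \cite{BG}, in the
form given in \cite{BV}. We need the following consequence of the
Balog--Szemer\'edi--Gowers theorem, see \cite[Lemma 15]{Va1} or
\cite[Lemma C]{BV}.

\begin{lemc}[Bourgain, Gamburd]
Let $\eta$ be a symmetric probability measure on a finite group, and
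suppose that $\|\eta*\eta\|_2>\|\eta\|_2/K$ with $K>2$. Then there is
a symmetric set $A$ such that
\[
|A|\ll K^R\|\eta\|_2^{-2},\qquad
|A.A.A|\ll K^R|A|,\qquad
(\eta*\eta)(A)\gg K^{-R},
\]
where $R$ and the implied constants are absolute.
\end{lemc}

We also quote three facts about $G_p$ and $H_p$, for $p$ large in
terms of $d$.
\begin{enumerate}
\item[(F1)] A subset of $G_p$ or $H_p$ of density greater than
$(p/8)^{-1/3}$ has the whole group as its triple product. This is
Gowers's theorem \cite[Corollary 1]{NP} combined with Lemma
\ref{lm_local}. In particular, it applies to any subset of $G_p$ that
maps onto $H_p$.
\item[(F2)] The group $H_p$ is a product of $O_d(1)$ copies of any
nontrivial conjugacy class \cite{EGH}.
\item[(F3)] If $x\in\mathfrak{sl}_d(\F_p)$ is nonzero, every element
of $\mathfrak{sl}_d(\F_p)$ is a sum of $O_d(1)$ elements
$\pm gxg^{-1}$ with $g\in G_p$ \cite[Lemma 5]{BV}.
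\end{enumerate}

\begin{lem}
\label{lm_gen}
Suppose that all prime factors of $r$ are large in terms of $d$. Let
$B\subset G_r$ be a symmetric set that maps onto $H_p$ for each $p|r$.
Then every element of $G_r$ is a product of at most $C$ elements of
$B$, where $C$ depends only on $d$ and $\Omega(r)$.
\end{lem}

\begin{proof}
Call an element short if it is a product of boundedly many elements of
$B$. The bound will be enlarged boundedly many times. By (F1), we may
assume that $B$ maps onto each $G_p$.

Let $p\ne p'$ be prime factors of $r$. We claim that some short
element is trivial modulo $p'$ and non-central modulo $p$. Choose a
section $\psi:G_{p'}\to B$ of the reduction map. If the claim fails,
then all elements $\psi(x)\psi(y)\psi(xy)^{-1}$ and
$b\,\psi(b\bmod p')^{-1}$, $b\in B$, are trivial in $H_p$. So $\psi$
induces a homomorphism of $G_{p'}$ onto $H_p$. This is impossible,
since the only simple quotient of $G_{p'}$ is $H_{p'}$, which is not
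isomorphic to $H_p$.

Taking products of conjugates and using (F2) and (F1), we see that the
short elements trivial modulo $p'$ map onto $G_p$. Given a short $x$
that is non-central modulo $p$, we can therefore find a short $y$,
trivial modulo $p'$, such that $xyx^{-1}y^{-1}$ is non-central modulo
$p$. This commutator is trivial modulo $p'$, and also modulo every
prime for which $x$ is trivial. Repeating this for each $p'$ gives a
short element that is non-central modulo $p$ and trivial modulo all
other prime factors of $r$. We apply (F2) and (F1) once more and let
$p$ vary. It follows that the short elements map onto $G_s$, where $s$
is the product of the primes dividing $r$.

It remains to raise the exponents one at a time. Suppose that the
short elements map onto $G_s$, that $p^a$ is the exact power of $p$ in
$s$ with $a\ge1$, and that $ps|r$. Choose a section $\psi$ from $G_s$
to the short elements. We show that $\psi$ is not a homomorphism
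modulo $ps$.

The element of $G_s$ equal to $1+E_{12}$ modulo $p^a$ and to $1$
modulo $s/p^a$ has order $p^a$. Write its image under $\psi$ as $1+Y$.
Then $p^a|Y^2$ and $p^{2a}|Y^4$ in the $p$-component. Since $p\ge5$,
the binomial theorem gives
\[
(1+Y)^{p^a}\equiv1+p^aE_{12}\not\equiv1\pmod{p^{a+1}}.
\]
So $\psi$ is not a homomorphism modulo $ps$, and some
$\psi(x)\psi(y)\psi(xy)^{-1}$ is a nontrivial element of the kernel of
$G_{ps}\to G_s$.

The map $g\mapsto(g-1)/s$ identifies this kernel with the additive
group $\mathfrak{sl}_d(\F_p)$, and conjugation with the adjoint
action. By (F3), the short elements cover the kernel. Hence they map
onto $G_{ps}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr_few}]
In this proof, constants may depend on $\kappa$ as well as $d$. Note
that $\Omega(r)\le1/\kappa$. Let $\nu$ be the image on $G_r$ of the
measure that gives mass $1/2$ to the identity and spreads the rest
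uniformly over $S$. It acts in any representation $\rho$ as a
nonnegative operator of norm $1-\la(\rho)/(2|S|)$. Put
\[
\gamma=\frac{\min_{p|r}\la_p}{2|S|}\in(0,1],\qquad
t=\lceil d^2\gamma^{-1}\log r\rceil.
\]
Then $(1-\gamma)^t\le1/|H_p|$ for each $p|r$. For all $t'\ge t$, the
image of $\nu^{(t')}$ on $H_p$ is thus at most twice the uniform
measure.

We claim that there is $\delta>0$ such that, for $\eta=\nu^{(t')}$
with $t'\ge t$,
\begin{equation}
\label{eq_flat}
\|\eta\|_2^2>\frac{r^{\kappa/4}}{|G_r|}
\qquad\text{implies}\qquad
\|\eta*\eta\|_2\le r^{-\delta}\|\eta\|_2.
\end{equation}
Otherwise, apply Lemma C with $K=r^\delta$. The image of $A$ in $H_p$
has density $\gg r^{-R\delta}\ge p^{-R\delta/\kappa}$. If $\delta$ is
small and $r$ is large, (F1) shows that $A.A.A$ maps onto every $H_p$.
By Lemma \ref{lm_gen}, every element of $G_r$ is a product of at most
$3C$ elements of $A$. For symmetric $A$ and $l\ge3$ we have
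$|\prod_lA|\le(|A.A.A|/|A|)^{l-2}|A|$ by \cite[Lemma 2.2]{Hel}. Hence
\[
|G_r|\ll K^{3CR}|A|\ll r^{(3C+1)R\delta-\kappa/4}|G_r|.
\]
This is false for small $\delta$ and large $r$, which proves
(\ref{eq_flat}).

Since $|G_r|\le r^{d^2}$, boundedly many applications of
(\ref{eq_flat}) give some $T\ll\gamma^{-1}\log r$ with
$|G_r|\,\|\nu^{(T)}\|_2^2\le r^{\kappa/4}$.

Let $\rho$ be a nontrivial irreducible representation of $G_r$. By
Lemma \ref{lm_local}, its dimension, and so its multiplicity in the
regular representation, is at least $r^\kappa/8$. Taking the trace of
convolution by $\nu^{(2T)}$, we get
\[
\frac{r^\kappa}8\Big(1-\frac{\la(\rho)}{2|S|}\Big)^{2T}
\le|G_r|\,\|\nu^{(T)}\|_2^2\le r^{\kappa/4}.
\]
For large $r$ this gives
$\la(\rho)/(2|S|)\ge1-\exp(-\kappa\log r/(4T))\gg\gamma$. Therefore
$\la(\rho)\gg\min_{p|r}\la_p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alo} N. Alon, Eigenvalues and expanders,
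\emph{Combinatorica} 6 (1986).

\bibitem{AY} H. Araki and S. Yamagami, An inequality for
Hilbert--Schmidt norm, \emph{Comm. Math. Phys.} 81 (1981).

\bibitem{BB} O. Becker and E. Breuillard, Uniform expansion in finite
groups of Lie type, arXiv:2608.00755.

\bibitem{BG} J. Bourgain and A. Gamburd, Uniform expansion bounds for
Cayley graphs of $SL_2(\F_p)$, \emph{Ann. of Math.} 167 (2008).

\bibitem{BV} J. Bourgain and P. P. Varj\'u, Expansion in
$SL_d(\Z/q\Z)$, $q$ arbitrary, \emph{Invent. Math.} 188 (2012).
Numbering as in arXiv:1006.3365.

\bibitem{BrG} E. Breuillard and A. Gamburd, Strong uniform expansion
in $SL(2,p)$, \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{BGGT} E. Breuillard, B. Green, R. Guralnick and T. Tao,
Expansion in finite simple groups of Lie type,
\emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, Approximate
subgroups of linear groups, \emph{Geom. Funct. Anal.} 21 (2011).

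\bibitem{DLV} H. Derksen, C. H. Lee and E. Viola, Boosting uniformity
in quasirandom groups: fast and simple, arXiv:2409.06932.

\bibitem{Din} O. Dinai, Uniform poly-log diameter bounds for some
families of finite groups, arXiv:math/0608483.

\bibitem{EGH} E. W. Ellers, N. Gordeev and M. Herzog, Covering numbers
for Chevalley groups, \emph{Israel J. Math.} 111 (1999).

\bibitem{GV} W. T. Gowers and E. Viola, Interleaved group products,
arXiv:1804.09787.

\bibitem{Hel} H. A. Helfgott, Growth and generation in
$SL_2(\Z/p\Z)$, \emph{Ann. of Math.} 167 (2008).

\bibitem{LV} E. Lindenstrauss and P. P. Varj\'u, Spectral gap in the
group of affine transformations over prime fields, arXiv:1409.3564.

\bibitem{LW} A. Lubotzky and B. Weiss, Groups and expanders, in
\emph{Expanding graphs}, Amer. Math. Soc., 1993.

\bibitem{NP} N. Nikolov and L. Pyber, Product decompositions of
quasirandom groups and a Jordan type theorem,
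\emph{J. Eur. Math. Soc.} 13 (2011).

\bibitem{PSt} R. T. Powers and E. St{\o}rmer, Free states of the
canonical anticommutation relations, \emph{Comm. Math. Phys.} 16
(1970).

\bibitem{PS} L. Pyber and E. Szab\'o, Growth in finite simple groups
of Lie type, \emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem{SS1} A. Salehi Golsefidy and S. Srinivas, Random walks on
direct products of groups, \emph{J. Eur. Math. Soc.}

\bibitem{SS2} A. Salehi Golsefidy and S. Srinivas, Random walks on
group extensions, \emph{Trans. Amer. Math. Soc.}

\bibitem{SX} P. Sarnak and X. Xue, Bounds for multiplicities of
automorphic representations, \emph{Duke Math. J.} 64 (1991).

\bibitem{Uhl} A. Uhlmann, The ``transition probability'' in the state
space of a $*$-algebra, \emph{Rep. Math. Phys.} 9 (1976).

\bibitem{Va1} P. P. Varj\'u, Expansion in $SL_d(O_K/I)$, $I$
square-free, arXiv:1001.3664.

\bibitem{Va2} P. P. Varj\'u, Random walks in compact groups,
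arXiv:1209.1745.

\end{thebibliography}

\end{document}
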